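\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mean}{\mathsf{m}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\id}{{\rm id}}

\title[Ends of subalgebras and amenable absorption]{Ends of subalgebras and amenable absorption for hyperbolic groups and free quantum groups}
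\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cM$ be the von Neumann algebra of a hyperbolic group or of a free orthogonal quantum group $O_N^+$, $N\geq 3$. We prove that every diffuse amenable subalgebra $\cQ\subseteq\cM$ has at most two ends, in the sense that the $\cQ$-central extensions of the trace to the boundary crossed product form a centrally symmetric convex set. Its centre determines a canonical amenable envelope of $\cQ$. We deduce several cases of the Peterson--Thom conjecture for $\cM$. It holds for subalgebras with diffuse centre. It also holds for every diffuse subalgebra that commutes with a self-adjoint Lipschitz element of absolutely continuous distribution. Finally, an irreducible hyperfinite subfactor of $\cM$ lies in at most three maximal amenable subalgebras.
\end{abstract}

\maketitle

\section{Introduction}

Ozawa and Popa \cite{OzawaPopa} discovered that free group factors are strongly solid: a diffuse amenable subalgebra remains amenable when its normalizer is adjoined. The same holds for hyperbolic groups \cite{ChifanSinclair} and for the quantum groups $O_N^+$ \cite{Isono}, \cite{FimaVergnioux}. Caspers \cite{Caspers} extended this to all free orthogonal and unitary quantum groups by estimating the gradient form of a Dirichlet form.

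Strong solidity is a special case of a stronger phenomenon, conjectured for free group factors by Peterson and Thom \cite{PetersonThom}: every diffuse amenable subalgebra should have a \emph{unique} maximal amenable extension. The following is known.
\begin{enumerate}
\item The conjecture is true for free group factors. Hayes \cite{Hayes} reduced it to a statement on random matrices, which was proved in \cite{BelinschiCapitaine}, \cite{BordenaveCollins}. Subalgebras of the generator and radial masas had been treated before \cite{Houdayer}, \cite{Wen}.
\item The conjecture is expected to hold for all hyperbolic groups \cite[Conjecture 5.7]{ACFI}, where such matrix models are not available. Subalgebras coming from maximal amenable subgroups are treated in \cite{BoutonnetCarderi}, \cite{ACFI}.
\item The analogue for measured equivalence relations is true \cite{Bowen}. It rests on the principle, going back to Adams \cite{Adams}, that an amenable subrelation has at most two ends.
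\end{enumerate}

Adams argues that three boundary points determine a bounded region. This argument does not apply to a von Neumann subalgebra, whose boundary points are operator valued and need not commute with each other. In this paper we prove his principle for subalgebras by another method.

\vspace{0.3cm}

Let $\cM$ be $L(\Gamma)$ with $\Gamma$ hyperbolic, or $L_\infty(O_N^+)$ with $N\geq 3$. Let $\cT\subseteq B(L_2(\cM))$ be generated by the reduced C$^\ast$-algebra and the Gromov compactification, respectively the compactification of Vaes and Vergnioux \cite{VaesVergnioux}. For a subalgebra $\cQ\subseteq \cM$ let $S_\cQ$ be the set of $\cQ$-central states on $\cT$ that extend the trace; see Section \ref{Sect=States} for the precise meaning.

\vspace{0.3cm}

\noindent {\bf Theorem A.} For every diffuse amenable $\cQ\subseteq\cM$ there is a unique $\psi_\cQ\in S_\cQ$ such that $\phi\leq 2\psi_\cQ$ for all $\phi\in S_\cQ$. Equivalently, $S_\cQ$ is symmetric about $\psi_\cQ$.

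\vspace{0.3cm}

If $\cQ$ is generated by a group element of infinite order, then $\psi_\cQ$ comes from the uniform measure on its two fixed points. So the constant $2$ is optimal. We write $\widehat{\cQ}$ for the centralizer of $\psi_\cQ$ in $\cM$.

\vspace{0.3cm}

\noindent {\bf Theorem B.} Let $\cQ\subseteq\cM$ be diffuse and amenable.
\begin{enumerate}[(i)]
\item $\widehat{\cQ}$ is amenable and contains the normalizer of $\cQ$. Commuting diffuse amenable subalgebras have the same $\widehat{\cQ}$. Two subalgebras with diffuse centres and diffuse intersection generate an amenable algebra.
\item Suppose that $\cQ$ commutes with a self-adjoint element of the (quantum) group algebra, or more generally a self-adjoint Lipschitz element, whose distribution is absolutely continuous. Then $\cQ$ has a unique maximal amenable extension.
\item If $\cQ'\cap\cM=\mathbb{C}$, then $\cQ$ has at most three maximal amenable extensions.
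\end{enumerate}

\vspace{0.3cm}

Part (i) contains strong solidity of $\cM$, with a proof that uses neither weak compactness nor a completely bounded approximation property. Part (ii), applied to $\gamma+\gamma^{-1}$, gives amenable absorption for infinite maximal amenable subgroups of $\Gamma$. Part (iii) needs no regularity of $\cQ$ at all, and it has a version for all masas (Theorem \ref{Thm=Three}). We do not settle the full conjecture; Remark \ref{Rmk=Open} says what is missing. We also do not treat quantum groups that are not of Kac type.

\vspace{0.3cm}

Our starting point is the main estimate of \cite{Caspers}. If $\Delta$ is a length operator and $f=[\Delta,b]$, then $f(xy)-f(x)y$ is, up to sign, the gradient expression that is shown there to be small for fixed $y$ and long $x$. We allow $y$ to be long as well, and bound this defect in terms of the part of $x$ that survives in the product. This yields a Cotlar identity with compact error. On free groups a Cotlar identity was found by Mei and Ricard \cite{MeiRicard}, and the resulting $L_4$-estimate goes back to Ozawa \cite{OzawaComment}. The new step is to average the identity over $\cQ$. It then becomes a quadratic equation satisfied by every $\cQ$-central state, and Theorem A expresses the symmetry of its solutions.

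The use of central states to study maximal amenability is due to Boutonnet and Carderi \cite{BoutonnetCarderi}. Theorem A should also be compared with the conjecture of Kuhn and Steger that an irreducible tempered representation of a free group has at most two irreducible boundary realizations \cite{KuhnSteger}, \cite{HKS}.

\vspace{0.3cm}

\noindent {\it Structure.} Section \ref{Sect=Prelim} fixes notation. Section \ref{Sect=Cotlar} introduces an abstract notion of boundary and derives the Cotlar identity. Section \ref{Sect=Symmetry} proves Theorems A and B(i) in that generality. Section \ref{Sect=Examples} verifies the axioms for hyperbolic groups and for $O_N^+$. Sections \ref{Sect=Absorption} and \ref{Sect=Three} prove Theorems B(ii) and B(iii).

\section{Preliminaries}\label{Sect=Prelim}

\subsection{Von Neumann algebras}
Throughout, $\cM$ has separable predual and a normal faithful tracial state $\tau$. Subalgebras are unital von Neumann subalgebras. We regard $x\in\cM$ both as a vector in $L_2(\cM)$ and as an operator of left multiplication. To keep the two apart we write $f[x]$ for the image of the vector $x$ under $f\in B(L_2(\cM))$, and $fx$ for the product of operators. We put $f^r=Jf^\ast J$. Thus $f^r[x]=f^\ast[x^\ast]^\ast$, and $y^r[x]=xy$ for $y\in\cM$. The letter $C$ denotes constants that may change from line to line.

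\subsection{Averaging means}
An {\bf averaging mean} for a subalgebra $\cQ$ is a state $\mean$ on the bounded $\Vert\cdot\Vert_2$-continuous functions on $\cU(\cQ)$ that is invariant under $u\mapsto u^\ast$, and under left and right translation by some subgroup $G\subseteq\cU(\cQ)$ generating $\cQ$. The variable of a mean is always called $u$, and means of vectors or operators are taken weakly. An amenable $\cQ$ is generated by an increasing sequence of finite dimensional subalgebras. An ultralimit of the Haar measures of their unitary groups is then an averaging mean.

If $\zeta$ is a vector in a normal $\cQ$-$\cQ$-bimodule, then $\mean(u\zeta u^\ast)$ is central and lies in the closed convex hull of the orbit of $\zeta$. So it is the orthogonal projection of $\zeta$ onto the central vectors. If $\cQ$ is diffuse, the coarse bimodule has no non-zero central vectors, so $\mean\vert\langle u,x\rangle\vert^2=0$ for $x\in L_2(\cM)$. Consequently
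\begin{equation}\label{Eqn=Compact}
\mean\Vert K(u)\Vert=0\qquad\text{for every compact operator $K$ from $L_2(\cM)$ to a Banach space.}
\end{equation}

\subsection{Free orthogonal quantum groups}\label{Sect=ON}
Let $N\geq3$ and let $0<q<1$ satisfy $q+q^{-1}=N$. By \cite{Banica} the irreducible representations of $O_N^+$ act on the ranges $H_n\subseteq(\mathbb{C}^N)^{\otimes n}$ of the Jones--Wenzl projections $\pi_n$, and they obey the fusion rules of $SU(2)$. The dimension $d_n$ of $H_n$ is comparable to $q^{-n}$. Let $\iota_{a,b}:H_{a+b}\to H_a\otimes H_b$ be the inclusion and let $t_c\in H_c\otimes H_c$ be an invariant unit vector. If $H_k$ occurs in $H_n\otimes H_m$ we write
\begin{equation}\label{Eqn=abc}
n=a+c,\qquad m=c+b,\qquad k=a+b.
\end{equation}
We use two facts from \cite[Appendix A]{VaesVergnioux}, with $C$ depending only on $N$:
\begin{gather}
\Vert(\pi_{i+j}\otimes 1)(1\otimes\pi_{j+l})-\pi_{i+j+l}\Vert\leq Cq^{j},\label{Eqn=JW}\\
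\iota_{a,b}^\ast(1\otimes t_c^\ast\otimes1)(\iota_{a,c}\otimes\iota_{c,b})=\kappa\, U\quad\text{with }\kappa\geq C^{-1}.\label{Eqn=U}
\end{gather}
Here $U:H_n\otimes H_m\to H_k$ is a coisometric intertwiner. Schur orthogonality identifies the $n$-th coefficient space $L_n\subseteq L_2(O_N^+)$ unitarily with $H_n\otimes\overline{H_n}$. If $p_k$ is the projection onto $L_k$, then
\begin{equation}\label{Eqn=Product}
p_k[xy]=(d_nd_m/d_k)^{1/2}\,(U\otimes\overline{U})(x\otimes y),\qquad x\in L_n,\ y\in L_m.
\end{equation}
Since $O_N^+$ is of Kac type, $t_c$ is maximally entangled and partial traces of intertwiners are intertwiners.

\section{Hyperbolic boundaries and a Cotlar identity}\label{Sect=Cotlar}

\subsection{The axioms}
A {\bf length decomposition} of $\cM$ is an orthogonal decomposition $L_2(\cM)=\bigoplus_{n\geq0}L_n$ into finite dimensional self-adjoint subspaces of $\cM$ with $L_0=\mathbb{C}1$ and $L_nL_m\subseteq\bigoplus_{\vert n-m\vert\leq k\leq n+m}L_k$. Let $p_n$ be the projection onto $L_n$, let $\Delta=\sum_n np_n$, and let $\cA$ be the $\ast$-algebra spanned by the $L_n$.

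\begin{dfn}\label{Dfn=Boundary}
A {\bf hyperbolic boundary} for $\cM$ consists of a length decomposition and a set $\cF\ni 1$ of bounded self-adjoint operators preserving every $L_n$, with the following properties. For $f,g\in\cF$ there are $C>0$ and $0<\theta<1$ such that for all $k,m,n$ and $x\in L_n$:
\begin{enumerate}[(H1)]
\item $\Vert p_k\,x\,p_m\Vert\leq C\Vert x\Vert_2$;
\item $\Vert p_k(fx-f[x])p_m\Vert\leq C\theta^{k+n-m}\Vert x\Vert_2$;
\item $\Vert (fg^r-g^rf)p_n\Vert\leq C\theta^n$.
\end{enumerate}
Moreover:
\begin{enumerate}[(H1)]\setcounter{enumi}{3}
\item the closed linear span $\cT$ of $\cA\cF$ is a nuclear C$^\ast$-algebra.
\end{enumerate}
\end{dfn}

\noindent {\bf Assumption.} Outside Section \ref{Sect=Examples}, a hyperbolic boundary for $\cM$ is fixed.

\vspace{0.3cm}

Let $\cT_0\subseteq\cT$ be the $\ast$-algebra generated by $\cA$ and $\cF$. Every $f\in\cT_0$ has finite propagation, meaning that $p_kfp_m=0$ for $\vert k-m\vert$ large. In particular $f[\cA]\subseteq\cA$.

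\begin{prop}\label{Prop=Cotlar}
Let $f,g\in\cT_0$. Then $fg^r-g^rf$ is compact, and
\begin{equation}\label{Eqn=Cotlar}
\Lambda_{f,g}(x)=fxg-f[x]\,g-f\,g^r[x]+(fg^r)[x],\qquad x\in\cA,
\end{equation}
extends to a compact operator $L_2(\cM)\to\cT$.
\end{prop}
\begin{proof}
Put $R_f(x)=fx-f[x]$. We first extend (H2) and (H3) to $\cT_0$. We have $R_f=0$ for $f\in\cA$ and $R_{fg}(x)=fR_g(x)+R_f(g[x])$. By finite propagation (H2) holds on $\cT_0$. For $y\in\cA$ the vector $(fy^r-y^rf)[x]$ is the image of $y$ under $R_f(x)$, so (H2) gives (H3) for $f\in\cF$ and $g=y$. Applying $T\mapsto T^r$ gives (H3) for $f\in\cA$ and $g\in\cF$. The Leibniz rule then gives (H3) on $\cT_0$, which proves the first claim.

Put $R_g'(x)=xg-g^r[x]=R_{g^\ast}(x^\ast)^\ast$. For $x\in L_n$ we have $\Vert p_kR_g'(x)p_m\Vert\leq C\theta^{m+n-k}\Vert x\Vert_2$. Now
\[
\Lambda_{f,g}(x)=R_f(x)g-R_f(g^r[x])=fR_g'(x)-R'_g(f[x])+(fg^r-g^rf)[x].
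\]
Use the first expression if $k\geq m$. Use the second, with (H1) and (H3), if $k<m$. In both cases $\Vert p_k\Lambda_{f,g}(x)p_m\Vert\leq C\theta^n\Vert x\Vert_2$. These blocks vanish for $\vert k-m\vert>n+C$. So $\Vert\Lambda_{f,g}(x)\Vert\leq C(n+1)\theta^n\Vert x\Vert_2$ on $L_n$, and this bound is summable in $n$.
\end{proof}

\begin{lem}\label{Lem=L4}
For $f\in\cT_0$ there is $C$ such that $\Vert f[y]\Vert_4\leq C\Vert y\Vert$ for all $y\in\cM$. If $\mean$ is an averaging mean for a diffuse subalgebra, then
\begin{equation}\label{Eqn=RightLinear}
\mean\Vert f[uv]-f[u]v\Vert_2=0,\qquad v\in\cM.
\end{equation}
\end{lem}
\begin{proof}
Let $x,y\in\cA$ and expand $\langle\Lambda_{f^\ast,f}(x)y,y\rangle$ by \eqref{Eqn=Cotlar}. The first term is $\tau(xf[y]f[y]^\ast)$. Each of the other three is at most $\Vert f\Vert^2\Vert x\Vert_2\Vert y\Vert^2$ in modulus. Hence $\Vert f[y]\Vert_4^2=\Vert f[y]f[y]^\ast\Vert_2\leq C\Vert y\Vert^2$. This passes to $y\in\cM$ by Kaplansky's theorem. For $v_0\in\cA$ it follows that
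\[
\Vert f[uv]-f[u]v\Vert_2\leq\Vert f\Vert\Vert v-v_0\Vert_2+C\Vert v-v_0\Vert_4+\Vert(fv_0^r-v_0^rf)[u]\Vert_2 .
\]
The last term has mean zero by \eqref{Eqn=Compact}, and the other two can be made arbitrarily small.
\end{proof}

\subsection{Boundary states}\label{Sect=States}
Let $S$ be the set of states on $\cT$ that agree with $\tau$ on $\cA$. For $\phi\in S$ let $(\cH_\phi,\xi_\phi)$ be its GNS-space and cyclic vector. The map $x\mapsto x\xi_\phi$ extends to an isometry $V_\phi:L_2(\cM)\to\cH_\phi$, and we write $x\xi_\phi=V_\phi x$ for all $x\in L_2(\cM)$.

For $g\in\cT_0$, applying $\phi$ to $\Lambda_{g^\ast,g}(x)$ gives $\vert\phi(g^\ast xg)\vert\leq C\Vert x\Vert_2$ for $x\in\cA$. Therefore the action of $\cA$ on $\cH_\phi$ extends to a normal action of $\cM$. Let $\cW$ be the von Neumann algebra generated by $\cT$ on $\bigoplus_{\phi\in S}\cH_\phi$. It contains $\cT$ and $\cM$, and it is injective by (H4). We identify $S$ with the set of normal states on $\cW$ that extend $\tau$.

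\begin{dfn}
For $\phi\in S$ and a subalgebra $\cQ\subseteq\cM$ put
\[
\cM_\phi=\{x\in\cM\mid\phi(xT)=\phi(Tx)\text{ for all }T\in\cW\},\qquad S_\cQ=\{\phi\in S\mid\cQ\subseteq\cM_\phi\}.
\]
\end{dfn}

The set $\cM_\phi$ is a von Neumann subalgebra. It is amenable, because $\tau(\Phi(T)x)=\phi(Tx)$, $x\in\cM_\phi$, defines a conditional expectation $\Phi:\cW\to\cM_\phi$. It commutes with the support of $\phi$. It also has a normal right action on $\cH_\phi$ commuting with $\cW$, given by $\rho(v)T\xi_\phi=Tv\xi_\phi$.

\section{Central symmetry and the amenable envelope}\label{Sect=Symmetry}

Let $\cQ\subseteq\cM$ be diffuse and amenable, with averaging mean $\mean$ and group $G$. Put $\cN=\cQ'\cap\cM$. For $T\in\cW$ put $T^\natural=\mean(u^\ast Tu)\in\cQ'\cap\cW$. Then $\phi(T^\natural)=\phi(T)$ for $\phi\in S_\cQ$, and on $\cM$ the map $x\mapsto x^\natural$ is the trace preserving expectation onto $\cN$.

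\subsection{Construction of the centre}
Equip the bounded continuous functions $\cU(\cQ)\to L_2(\cM)$ with the form $\mean\langle\alpha(u),\alpha'(u)\rangle$, and pass to the associated Hilbert space. The algebra $B(L_2(\cM))$ acts on it pointwise. Let $\xi$ be the function $\xi(u)=u$, and put
\[
\psi(f)=\langle f\xi,\xi\rangle=\mean\langle f[u],u\rangle,\qquad f\in\cT.
\]
Then $\psi\in S$. By \eqref{Eqn=Compact} the compact operators annihilate $B(L_2(\cM))\xi$. So by Proposition \ref{Prop=Cotlar} the algebras $\cT$ and $\cT^r$ preserve the closed span $\cK$ of $\cT\cT^r\xi$, and they commute on it.

The vector functional of $g^r\xi$ on $\cT$ is dominated by $\Vert g\Vert^2\psi$. Hence the action of $\cT$ on $\cK$ extends to a normal action of $\cW$. The anti-unitary $(\mathcal{J}\alpha)(u)=\alpha(u^\ast)^\ast$ fixes $\xi$ and satisfies $\mathcal{J}f^\ast\mathcal{J}=f^r$. So $T^r=\mathcal{J}T^\ast\mathcal{J}$ defines a normal anti-representation of $\cW$ on $\cK$ that commutes with $\cW$. For $x\in\cM$, continuity in $\Vert\cdot\Vert_2$ shows that $x\xi$ and $x^r\xi$ are the functions $xu$ and $ux$. Left invariance of $\mean$ gives $\psi(v^\ast fv)=\psi(f)$ for $v\in G$. Thus $\psi\in S_\cQ$.

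The isometry $I:L_2(\cM)\to\cK$, $x\mapsto x^r\xi$, intertwines the right actions of $\cM$. So $E(T)=I^\ast TI$ is a normal ucp map $\cW\to\cM$ with $\tau\circ E=\psi$. For $f\in\cT$ it is given by
\[
\tau(y^\ast E(f)x)=\mean\langle f[ux],uy\rangle,\qquad x,y\in\cM.
\]
By right invariance of $\mean$ the element $E(f)$ commutes with $G$. Since $I$ also intertwines the left actions of $\cN$, the map $E$ is a conditional expectation onto $\cN$. Taking $x=1$, and then adjoints and inverses, we find
\begin{equation}\label{Eqn=E}
E(f)=\mean(u^\ast f[u])=\mean(f^r[u]u^\ast),\qquad f\in\cT.
\end{equation}

\begin{lem}\label{Lem=Quadratic}
Let $\phi\in S_\cQ$ and let $f\in\cQ'\cap\cW$ be self-adjoint with $E(f)=0$. Then
\[
\phi(f^2)=-\langle f^r\xi,f\xi\rangle.
\]
\end{lem}
\begin{proof}
First take arbitrary $f,g\in\cT_0$, and let $x\in\cA$ and $u\in\cU(\cQ)$. Apply $\phi(u^\ast\,\cdot\,)$ to \eqref{Eqn=Cotlar}, and use centrality of $\phi$ in the term $\phi(u^\ast f\,g^r[x])$. This gives
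\[
\phi(u^\ast fxg)=\langle g\xi_\phi,(u^\ast f[x])^\ast\xi_\phi\rangle+\langle(g^r[x]u^\ast)\xi_\phi,f^\ast\xi_\phi\rangle-\langle(fg^r)[x],u\rangle+\phi(u^\ast\Lambda_{f,g}(x)).
\]
By Kaplansky's theorem this holds for all $x\in\cM$. We put $x=u$ and take the mean. The last term disappears by \eqref{Eqn=Compact}. If $P$ is the projection of $\cH_\phi$ onto its $\cQ$-central vectors, then \eqref{Eqn=E} yields
\[
\langle g\xi_\phi,Pf^\ast\xi_\phi\rangle=\phi(E(f)g)+\phi(fE(g))-\langle g^r\xi,f^\ast\xi\rangle .
\]
Both sides are separately normal in $f$ and $g$, so this holds for all $f,g\in\cW$. If $f=g$ is as in the statement, then $f\xi_\phi$ is central and the claim follows.
\end{proof}

\begin{thm}\label{Thm=Symmetry}
Every $\phi\in S_\cQ$ satisfies $\phi\leq2\psi$, and $\psi$ is the only element of $S_\cQ$ with this property. Moreover, the support $s$ of $\psi$ is central in $\cQ'\cap\cW$, and $T\mapsto 2E(T)s-T$ is an involutive automorphism of $\cE=(\cQ'\cap\cW)s$ with fixed point algebra $\cN s$.
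\end{thm}
\begin{proof}
We have $s\in\cQ'\cap\cW$, $(1-s)\xi=0$ and $E(1-s)=0$. Lemma \ref{Lem=Quadratic} with $f=1-s$ gives
\begin{equation}\label{Eqn=Support}
\phi(1-s)=0,\qquad\phi\in S_\cQ.
\end{equation}
Next let $f$ be as in Lemma \ref{Lem=Quadratic} and take $\phi=\psi$. Then
\[
\Vert f\xi+f^r\xi\Vert^2=2\psi(f^2)+2\langle f^r\xi,f\xi\rangle=0.
\]
On the other hand $x^r\xi=x\xi$ for $x\in\cN$. So, writing $\sigma(f)=2E(f)-f$, we have
\[
f^r\xi=\sigma(f)\xi\qquad\text{for all }f\in\cQ'\cap\cW.
\]
Since the left and right actions commute, for $f,g\in\cQ'\cap\cW$ we get
\[
\sigma(fg)\xi=g^rf^r\xi=g^r\sigma(f)\xi=\sigma(f)\sigma(g)\xi.
\]
This means that $\sigma(fg)s=\sigma(f)\sigma(g)s$. By \eqref{Eqn=Support},
\[
2\psi(f^\ast f)-\phi(f^\ast f)=\phi(\sigma(f^\ast f))=\phi(\sigma(f)^\ast\sigma(f))\geq0 .
\]
So $\phi\leq2\psi$ on $\cQ'\cap\cW$. Composing with $T\mapsto T^\natural$ gives $\phi\leq 2\psi$ on $\cW$.

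The inequality says exactly that $S_\cQ$ is invariant under the reflection $\phi\mapsto2\psi-\phi$. The reflections in two distinct points compose to a non-zero translation, which cannot preserve a non-empty bounded set. This proves uniqueness.

Finally, $(1-s)\sigma(f)\xi=f^r(1-s)\xi=0$, so $(1-s)\sigma(f)s=0$. As $\sigma^2=\id$, the projection $s$ is central in $\cQ'\cap\cW$. The last assertion now follows from $\sigma(fg)s=\sigma(f)\sigma(g)s$ and $E(fs)=E(f)$.
\end{proof}

We think of $\cE$ as the algebra of ends of $\cQ$. The automorphism passes from an end to the opposite one.

\subsection{The envelope}
By uniqueness $\psi$ does not depend on $\mean$. We denote it by $\psi_\cQ$, and we call $\widehat{\cQ}=\cM_{\psi_\cQ}$ the {\bf envelope} of $\cQ$.

\begin{cor}\label{Cor=Envelope}
Let $\cQ,\cQ_1,\cQ_2\subseteq\cM$ be diffuse and amenable.
\begin{enumerate}
\item $\widehat{\cQ}$ is amenable and contains the normalizer of $\cQ$. In particular it contains $\cQ'\cap\cM$.
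\item If $\cQ\subseteq\cP\subseteq\widehat{\cQ}$, then $\psi_\cP=\psi_\cQ$.
\item If $\cQ_1$ and $\cQ_2$ commute, then $\psi_{\cQ_1}=\psi_{\cQ_2}$.
\item If $\cP_1,\cP_2\subseteq\cM$ have diffuse centres and diffuse intersection, then $\cP_1\vee\cP_2$ is amenable.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Every $\cM_\phi$ is amenable. A unitary normalizing $\cQ$ acts on $S_\cQ$ by an affine bijection, so it fixes the centre of symmetry.

(2) Since $\psi_\cQ$ is $\cP$-central, the reflection in $\psi_\cQ$ preserves $S_\cP\subseteq S_\cQ$. So $\psi_\cQ$ is the centre of $S_\cP$.

(3) By (1) we have $\cQ_i\subseteq\cQ_1\vee\cQ_2\subseteq\widehat{\cQ_i}$ for $i=1,2$. Now apply (2).

(4) By (1) the algebra $\cP_i$ lies in the envelope of its centre, so it is amenable. By (3) that envelope equals the envelope of $\cP_1\cap\cP_2$.
\end{proof}

\section{Hyperbolic groups and $O_N^+$ admit thin hyperbolic boundaries}\label{Sect=Examples}

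For Theorem B(ii) we need one more property. It expresses that a geodesic ray passes near only boundedly many points of each sphere. For $\phi\in S$ and $f\in\cT$ put
\[
Z_f=fV_\phi-V_\phi f:L_2(\cM)\to\cH_\phi.
\]

\begin{dfn}
A hyperbolic boundary is {\bf thin} if for all $\phi\in S$, $f\in\cF$ and $\varepsilon>0$ there is a bounded operator $Y:L_2(\cM)\to\cH_\phi$ with $\sup_n\Vert Yp_n\Vert_{HS}<\infty$ and
\begin{equation}\label{Eqn=Thin}
\Vert Z_fx\Vert^2\leq\varepsilon\Vert x\Vert_2^2+\Vert Yx\Vert\,\Vert x\Vert_2,\qquad x\in L_2(\cM).
\end{equation}
\end{dfn}

\subsection{Hyperbolic groups}

\begin{prop}\label{Prop=Groups}
If $\Gamma$ is hyperbolic, then $L(\Gamma)$ has a thin hyperbolic boundary.
\end{prop}
\begin{proof}
Let $L_n$ be spanned by the elements of word length $n$, and write $(\gamma\vert\gamma')=\frac12(\vert\gamma\vert+\vert\gamma'\vert-\vert\gamma^{-1}\gamma'\vert)$. Let $\cF$ consist of the real $f\in\ell_\infty(\Gamma)$ such that $\vert f(\gamma)-f(\gamma')\vert\leq C\theta^{2(\gamma\vert\gamma')}$ for some $C>0$ and $0<\theta<1$. The Gromov compactification $\overline{\Gamma}$ carries a visual metric, so $\cF$ spans a dense subalgebra of $C(\overline{\Gamma})$.

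Property (H1) is \cite[Section 4]{OzawaRieffel}. The matrix entry of $fx-f[x]$ at $(\gamma\gamma',\gamma')$ is $x_\gamma(f(\gamma\gamma')-f(\gamma))$. On the block in (H2) we have $2(\gamma\vert\gamma\gamma')=k+n-m$. So (H2) follows from (H1) applied to $\sum_\gamma\vert x_\gamma\vert\gamma$. The commutator in (H3) is zero. Finally, $\cT$ is a quotient of the full crossed product $C(\overline{\Gamma})\rtimes\Gamma$, which is nuclear because the action is amenable \cite[Section 5.3]{BrownOzawa}.

We turn to thinness. Let $f\in\cF$ and $\delta>0$, and write $V=V_\phi$. Take a continuous partition of unity $(h_i)_{i\in\mathbb{Z}}$ on $\mathbb{R}$ with $h_i$ supported in $[(i-1)\delta,(i+1)\delta]$. Put $f_i=h_i(f)$, so that $Z_f=\sum_{i,j}f_iZ_ff_j$ is a finite sum. For fixed $l$,
\[
\sum_if_iZ_ff_{i+l}=\sum_if_i(f-i\delta)Vf_{i+l}-\sum_i f_iV(f-i\delta)f_{i+l}.
\]
Since $\sum_if_i^2\leq1$, this has norm at most $(\vert l\vert+2)\delta$. So the terms with $\vert i-j\vert\leq2$ together have norm at most $20\delta$.

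The remaining terms add up to a finite sum $Y_0$ of operators $gVg'$, where $g,g'\in C(\overline{\Gamma})$ have disjoint supports. Gromov products between these supports are bounded by some $R$. We have $\Vert gVg'p_n\Vert_{HS}^2=\phi(F_n)$, where
\[
F_n(\gamma')=\sum_{\vert\gamma\vert=n}\vert g'(\gamma)\vert^2\vert g(\gamma\gamma')\vert^2 .
\]
A non-zero summand has $(\gamma\vert\gamma\gamma')\leq R$, that is, $(\gamma^{-1}\vert\gamma')\geq n-R$. By hyperbolicity these $\gamma^{-1}$ form a set whose diameter is bounded independently of $n$ and $\gamma'$. Hence $\sup_n\Vert F_n\Vert<\infty$. So $Y=\Vert Z_f\Vert Y_0$ satisfies \eqref{Eqn=Thin} if $\delta$ is small.
\end{proof}

\subsection{Free orthogonal quantum groups}
We use the notation of Section \ref{Sect=ON}. For $l\geq 0$ and self-adjoint $T\in B(H_l)$, put $f_n=\pi_n(T\otimes1)\pi_n\in B(H_n)$ if $n\geq l$, and $f_n=0$ otherwise. Let $f=f^T$ act on $L_n=H_n\otimes\overline{H_n}$ as $f_n\otimes1$. Let $\cF$ be the set of all these operators.

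\begin{prop}\label{Prop=ON}
For $N\geq3$ this is a thin hyperbolic boundary for $L_\infty(O_N^+)$.
\end{prop}
\begin{proof}
\noindent {\bf Step 1. Nuclearity.} The closed span of $\cF$ is the C$^\ast$-algebra $\mathcal{B}$ of \cite[Section 3]{VaesVergnioux}. It is shown in \cite[Sections 3 and 4]{VaesVergnioux} that $\mathcal{B}$ is invariant under left translation by the dual discrete quantum group, and that $\mathcal{B}/c_0$ is nuclear with amenable action, so that its full crossed product is nuclear. Invariance implies that $\cT$ is a C$^\ast$-algebra. Modulo compact operators it is a quotient of that crossed product. This gives (H4).

\vspace{0.3cm}

\noindent {\bf Step 2. The estimates.} For $a\geq l$ we have
\[
(f_a\otimes1)\pi_{a+b}=(\pi_a\otimes1)(1\otimes\pi_{a+b-l})(T\otimes1)\pi_{a+b}.
\]
So \eqref{Eqn=JW} gives, for all $a,b$ and with $C$ depending on $f$,
\begin{equation}\label{Eqn=Local}
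\Vert(f_a\otimes1)\iota_{a,b}-\iota_{a,b}f_{a+b}\Vert\leq Cq^a.
\end{equation}
Let $x\in L_n$ and $y\in L_m$, with $a,b,c$ as in \eqref{Eqn=abc}. Using the maps $\iota\otimes\overline{\iota}$ we view $x\in L_a\otimes L_c$ and $y\in L_c\otimes L_b$. The bilinear form $d_c\,t_c^\ast\otimes\overline{t_c^\ast}$ on $L_c\times L_c$ has a unitary matrix. Contracting with it gives $x\bullet y\in L_a\otimes L_b$ with $\Vert x\bullet y\Vert\leq\Vert x\Vert\Vert y\Vert$. By \eqref{Eqn=U} and \eqref{Eqn=Product},
\[
p_k[xy]=\frac{(d_nd_m/d_k)^{1/2}}{\kappa^2d_c}\,(\iota_{a,b}\otimes\overline{\iota_{a,b}})^\ast(x\bullet y).
\]
The scalar factor is bounded. This is (H1), as in \cite{Vergnioux}. The action of $f_a$ on the leg $L_a$ commutes with the contraction. So \eqref{Eqn=Local} and its adjoint give $\Vert p_k[f[xy]-f[x]y]\Vert_2\leq Cq^a\Vert x\Vert_2\Vert y\Vert_2$. As $2a=k+n-m$, this is (H2).

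The conjugation $J$ reverses the order of the tensor legs. So for $g\in\cF$ the operator $g^r$ acts on the leg $H_n$ by operators of the form $g_n^r=\pi_n(1\otimes T')\pi_n$, and $\Vert(1\otimes g^r_b)\iota_{a,b}-\iota_{a,b}g^r_{a+b}\Vert\leq Cq^b$. Since $f_a\otimes 1$ and $1\otimes g_b^r$ commute, taking $a=\lfloor n/2\rfloor$ and $b=n-a$ gives (H3).

\vspace{0.3cm}

\noindent {\bf Step 3. Thinness.} The decay $q^a$ is borderline for a Hilbert--Schmidt estimate, as in \cite[Section 6]{Caspers}. We gain a second factor $q^a$ by passing to second differences. After scaling we may assume that $T$ belongs to a self-adjoint basis $(T_i)_i$ of $B(H_l)$ that is orthonormal for $\Tr$. Write $f^i=f^{T_i}$ and $V=V_\phi$, and put
\[
Y=\sum_i\left((f^i)^2V-2f^iVf^i+V(f^i)^2\right).
\]
As $V$ is an isometry, $\sum_i\Vert Z_{f^i}x\Vert^2={\rm Re}\langle Yx,Vx\rangle$. So \eqref{Eqn=Thin} holds with $\varepsilon=0$.

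For $x\in L_n$ we have $Yx=D(x)\xi_\phi$, where
\[
D(x)=\sum_i\left((f^i)^2x-2f^i\,f^i[x]+(f^i)^2[x]\right)\in\cT.
\]
For $X:H_n\otimes H_m\to H_k$ put $\partial_iX=f^i_kX-X(f^i_n\otimes1)$. The identity $\sum_i(T_i\otimes1)X'(T_i\otimes1)=1\otimes(\Tr\otimes\id)(X')$ shows that $\sum_i\partial_i^2U$ is an intertwiner. So it equals $\lambda U$ for a scalar $\lambda$, and by \eqref{Eqn=Product} we have $p_kD(x)p_m=\lambda\,p_kxp_m$. By \eqref{Eqn=U} and \eqref{Eqn=Local} we have $\Vert\partial_iU\Vert\leq Cq^a$. Since $\partial_i$ is self-adjoint for the Hilbert--Schmidt inner product,
\[
0\leq\lambda=d_k^{-1}\sum_i\Vert\partial_iU\Vert_{HS}^2\leq Cq^{2a}.
\]
Let $x$ run through an orthonormal basis of $L_n$. By \eqref{Eqn=Product} and Schur's lemma, applied to the partial trace over $H_n$,
\[
\sum_xp_{m'}x^\ast p_kxp_m=\delta_{m,m'}\frac{d_nd_m}{d_k}\left(\frac{d_k}{d_m}\right)^2p_m .
\]
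Here $d_nd_k/d_m\leq Cq^{-2a}$. Therefore
\[
\Vert Yp_n\Vert_{HS}^2=\phi\Big(\sum_xD(x)^\ast D(x)\Big)\leq C\sum_{a\geq0}q^{4a}q^{-2a},
\]
which is finite and independent of $n$.
\end{proof}

Theorems A and B(i) now follow from Theorem \ref{Thm=Symmetry} and Corollary \ref{Cor=Envelope}.

\section{Amenable absorption}\label{Sect=Absorption}

We call $a\in\cM$ {\bf Lipschitz} if it preserves the domain of $\Delta$ and $[\Delta,a]$ is bounded. All elements of $\cA$ are Lipschitz.

In this section the boundary is thin, and $a=a^\ast$ is a Lipschitz element whose distribution has a density $w\in L_1(\mathbb{R})$. Put $A=W^\ast(a)$ and $u_t=e^{ita}$. Duhamel's formula and $\Delta[1]=0$ give
\begin{equation}\label{Eqn=Drift}
\Vert\Delta[u_t]\Vert_2\leq C_a\vert t\vert,\qquad C_a=\Vert[\Delta,a]\Vert.
\end{equation}
Let $\mean$ be an ultralimit, as $T\to\infty$, of the averages over $\{u_t\mid\vert t\vert\leq T\}$. This is an averaging mean for $A$, with $G=\{u_t\mid t\in\mathbb{R}\}$. We use it to realize $\psi=\psi_A$ and $\cH_\psi=\overline{\cW\xi}\subseteq\cK$ as in Section \ref{Sect=Symmetry}.

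The first lemma is a counting argument. The $u_t$ already span a space of linear growth, and a type II$_1$ algebra multiplies this growth by an arbitrary constant. Thinness does not leave room for that.

\begin{lem}\label{Lem=Count}
Let $\cP\subseteq\cM$, let $\phi\in S_\cP$, and let $z\in\cP$ be a central projection with $\cP z$ of type {\rm II}$_1$. Then $\mean\Vert\rho(z)Z_fu\Vert^2=0$ for all $f\in\cT$.
\end{lem}
\begin{proof}
We have $\Vert Z_f\Vert\leq2\Vert f\Vert$ and $Z_{xf}=xZ_f$ for $x\in\cA$. So we may assume $f\in\cF$. Call the mean in the statement $\beta$. By \eqref{Eqn=RightLinear}, for every unitary $v$ of $\cP z$,
\begin{equation}\label{Eqn=Beta}
\mean\Vert Z_f(uv)\Vert^2=\mean\Vert\rho(v)Z_fu\Vert^2=\beta.
\end{equation}
Fix $\varepsilon>0$, take $Y$ as in \eqref{Eqn=Thin}, and put $C_Y=\sup_n\Vert Yp_n\Vert_{HS}^2$. Fix $\delta>0$, and choose $D$ with $\int_{\{w>D\}}w<\delta^2/2$. Let $R>0$ and $K\in\mathbb{N}$ be arbitrary.

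No corner of $\cP z$ embeds into the abelian algebra $A$. By Popa's criterion \cite[Section 2]{Popa} there are unitaries $v_1,\ldots,v_K$ of $\cP z$ for which the numbers $\Vert E_A(v_iv_j^\ast)\Vert_2$, $i\neq j$, are as small as we like. We can therefore choose them together with a projection $e\in A$ such that $\Vert1-e\Vert_2\leq\delta$, $w\leq D$ on $e$, and the matrix $(eE_A(v_iv_j^\ast))_{i,j}$ has norm at most $2$. Put $y_i=ev_i$. By Plancherel's theorem, for $x\in L_2(\cM)$,
\[
\sum_i\int_{\mathbb{R}}\vert\langle u_ty_i,x\rangle\vert^2dt\leq2\pi D\sum_i\Vert E_A(y_ix^\ast)\Vert_2^2\leq4\pi D\Vert x\Vert_2^2.
\]
With $P_T=\sum_{n\leq RT}p_n$ this gives
\begin{equation}\label{Eqn=Short}
\frac{1}{2KT}\sum_i\int_{-T}^T\Vert YP_T[u_ty_i]\Vert^2dt\leq\frac{2\pi D}{KT}\Vert YP_T\Vert_{HS}^2\leq\frac{2\pi DC_Y(RT+1)}{KT}.
\end{equation}
Approximating $y_i$ in $\Vert\cdot\Vert_2$ by contractions in $\cA$ and using \eqref{Eqn=Drift}, we also get
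\begin{equation}\label{Eqn=Long}
\limsup_{T\to\infty}\sup_{\vert t\vert\leq T}\Vert(1-P_T)[u_ty_i]\Vert_2\leq C_a/R.
\end{equation}
Average \eqref{Eqn=Beta} over $v_1,\ldots,v_K$ and apply \eqref{Eqn=Thin}, \eqref{Eqn=Short} and \eqref{Eqn=Long}. The result is
\[
\beta\leq\varepsilon+\Vert Y\Vert(\delta+C_a/R)+(2\pi DC_YR/K)^{1/2}.
\]
Let $K\to\infty$, then $R\to\infty$, then $\delta\to0$, and finally $\varepsilon\to0$.
\end{proof}

\begin{lem}\label{Lem=Perfect}
In the situation of Lemma \ref{Lem=Count}, suppose that $\phi\leq2\psi$. Then $\cW z\xi\subseteq\overline{\cM\xi}$.
\end{lem}
\begin{proof}
As $\phi(z\,\cdot\,z)\leq2\psi$, there is $y\geq0$ in the commutant $\cW'$ of $\cW$ on $\cH_\psi$ with $\phi(zTz)=\langle yT\xi,\xi\rangle$. Fix $f\in\cT_0$. For self-adjoint $y'\in\cW'$ put
\[
\beta(y')=\mean\langle y'\alpha_u,\alpha_u\rangle,\qquad\text{where }\alpha_u=fu\xi-f[u]\xi\in\cH_\psi.
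\]
Lemma \ref{Lem=Count} says that $\beta(y)=0$. We have
\[
\langle y'\alpha_u,\alpha_u\rangle=\langle fu\,y'\xi,fu\xi\rangle-2{\rm Re}\langle fu\,y'\xi,f[u]\xi\rangle+\langle y'\xi,(f[u]^\ast f[u])\xi\rangle.
\]
So the $L_4$-estimate of Lemma \ref{Lem=L4} gives $\vert\beta(y')\vert\leq C\Vert y'\xi\Vert$. For $v\in G$, \eqref{Eqn=RightLinear} gives $\mean\Vert\alpha_{uv}-\rho(v)\alpha_u\Vert=0$, and hence $\beta(\rho(v)^\ast y\rho(v))=\beta(y)=0$. The operator $y_0=\mean(\rho(u)^\ast y\rho(u))$ lies in the strongly closed convex hull of these conjugates of $y$. Therefore $\beta(y_0)=0$.

Put $\eta=y_0^{1/2}\xi$ and $h=\mean(uzu^\ast)=E_{A'\cap\cM}(z)$. Then $\Vert x\eta\Vert=\Vert xh^{1/2}\Vert_2$ for $x\in\cM$, and we extend $x\mapsto x\eta$ to $L_2(\cM)$. Since $y_0$ commutes with $\rho(A)$,
\[
0=\beta(y_0)=\mean\Vert y_0^{1/2}\rho(u)^\ast\alpha_u\Vert^2=\mean\Vert f\eta-(f[u]u^\ast)\eta\Vert^2.
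\]
So $f\eta=b\eta$ with $b=\mean(f[u]u^\ast)\in L_2(\cM)$, and then $\mean\Vert(f[u]u^\ast-b)h^{1/2}\Vert_2=0$. As $h$ commutes with $u$, \eqref{Eqn=RightLinear} turns this into
\[
\mean\Vert f[h^{1/2}u]-bh^{1/2}u\Vert_2=0.
\]
This says that $fh^{1/2}\xi=(bh^{1/2})\xi$ in $\cK$. Since $f$ was arbitrary, $\cW h^{1/2}\xi\subseteq\overline{\cM\xi}$. Finally $z$ lies under the support of $h$, so $z\xi\in\overline{\cM h^{1/2}\xi}$.
\end{proof}

\begin{thm}\label{Thm=Absorption}
Every amenable subalgebra $\cP\subseteq\cM$ such that $\cP\cap A'$ is diffuse is contained in $\widehat{A}$. Hence $\widehat{A}$ is the unique maximal amenable extension of every diffuse subalgebra of $A'\cap\cM$.
\end{thm}
\begin{proof}
Let $B\subseteq\cP\cap A'$ be diffuse and abelian. By Corollary \ref{Cor=Envelope} we have $\psi_B=\psi$. Take any $\phi\in S_\cP$. Then $\phi\in S_B$, so $\phi\leq2\psi$ by Theorem \ref{Thm=Symmetry}. Let $z$ be the central projection of $\cP$ such that $\cP z$ is of type II$_1$ and $\cP(1-z)$ is of type I. It commutes with $B$, so $z\in\widehat{A}$.

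The algebra $\cP(1-z)$ is diffuse and of type I, so its centre $Z$ is diffuse. Thus $Bz\oplus Z$ is a diffuse abelian subalgebra that commutes with both $B$ and $\cP(1-z)$. Corollary \ref{Cor=Envelope} gives $\cP(1-z)\subseteq\widehat{A}$.

By Lemma \ref{Lem=Perfect} we have $\cW z\xi\subseteq\overline{\cM\xi}$. Applying $\rho(z)$ gives $\overline{\cW z\xi}=\overline{\cM z\xi}$. Since $\phi(z\,\cdot\,z)\leq2\psi(z\,\cdot\,z)$, there is a vector $\zeta$ in this space with
\[
\phi(zTz)-\psi(zTz)=\langle Tz\xi,\zeta\rangle,\qquad T\in\cW.
\]
The left hand side vanishes on $\cM$, so $\zeta=0$. Hence $\psi(z\,\cdot\,z)$ is $\cP z$-central, that is, $\cP z\subseteq\widehat{A}$. The last statement follows because $\widehat{A}$ is amenable and contains $A'\cap\cM$.
\end{proof}

With Propositions \ref{Prop=Groups} and \ref{Prop=ON} this proves Theorem B(ii).

\section{Related results: irreducible subfactors and masas}\label{Sect=Three}

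In this section neither thinness nor any regularity of the subalgebra is needed. The following contains Theorem B(iii).

\begin{thm}\label{Thm=Three}
Let $\cQ\subseteq\cM$ be diffuse and amenable with $\cQ'\cap\cM\subseteq\cQ$. There are amenable subalgebras $\cQ_+,\cQ_-\supseteq\cQ$ with the following property. For every amenable $\cP\supseteq\cQ$ there is a finite partition of unity $(z_i)_i$ by central projections of $\cQ$ such that each $z_i\cP z_i$ is contained in $\cQ_+$, $\cQ_-$ or $\widehat{\cQ}$. In particular, if $\cQ'\cap\cM=\mathbb{C}$, then every maximal amenable extension of $\cQ$ is one of these three algebras.
\end{thm}
\begin{proof}
We use the notation of Section \ref{Sect=Symmetry}. Here $\cN$ is the centre of $\cQ$, so $\cN s$ is central in $\cE$.

\vspace{0.3cm}

\noindent {\bf Step 1. The set $S_\cQ$.} Call $g\in\cE$ odd if the automorphism of Theorem \ref{Thm=Symmetry} sends it to $-g$, that is, if $E(g)=0$. Products of two odd elements lie in $\cN s$, and the sign of an odd self-adjoint element is odd. By a maximality argument there are a projection $p\in\cN$ and an odd self-adjoint $g$ with $g^2=ps$, such that $1-p$ annihilates all odd elements. An odd $g'$ then equals $(g'g)g$. So $\cE=\cN s+\cN g$, and $\cE$ is abelian.

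A state $\phi\in S_\cQ$ is determined by its restriction to $\cE$, because $\phi(T)=\phi(T^\natural s)$. By positivity this restriction is $\psi((1+hg)\,\cdot\,)$ for a self-adjoint contraction $h\in\cN p$. The values $h=\pm p$ are attained by
\[
\phi_\pm=\psi\left((1\pm g)^{1/2}\,\cdot\,(1\pm g)^{1/2}\right)\in S_\cQ.
\]
Put $\cQ_\pm=\cM_{\phi_\pm}$.

\vspace{0.3cm}

\noindent {\bf Step 2. The state $\psi$ is tracial on $ps\cW ps$.} For $x\in\cM$ we have $\psi(xg)=\psi(x^\natural g)=0$ and $\psi(gxg)=\psi(gx^\natural g)=\tau(px)$. So $\cH_0=\overline{\cM\xi}\oplus\overline{\cM g\xi}$ is an orthogonal sum, and it is an $\cM$-$\cQ$-subbimodule of $\cH_\psi$. We claim that $\cW g\xi\subseteq\cH_0$.

The vectors $\zeta\in\cH_0^\perp$ with $\Vert x\zeta\Vert\leq C_\zeta\Vert x\Vert_2$, $x\in\cM$, are dense in $\cH_0^\perp$. Fix one, and let $f,f'\in\cT_0$. By \eqref{Eqn=Cotlar}, for $x\in\cA$ and $u\in\cU(\cQ)$,
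\[
\langle fxf'\xi,\rho(u)\zeta\rangle=\langle f'\xi,f[x]^\ast\rho(u)\zeta\rangle+\langle f\,f'^{\,r}[x]\xi,\rho(u)\zeta\rangle+\langle\Lambda_{f,f'}(x)\xi,\rho(u)\zeta\rangle.
\]
This extends to $x\in\cM$ by continuity. Put $x=u$ and take the mean. If $P$ is the projection onto the central vectors and $\zeta_f=\mean(f[u]^\ast\rho(u)\zeta)\in\cH_0^\perp$, we get
\[
\langle fPf'\xi,\zeta\rangle=\langle f'\xi,\zeta_f\rangle+\langle fE(f')\xi,\zeta\rangle.
\]
This is normal in $f'$, so we may take $f'=g$. The right hand side then vanishes, and $\langle fg\xi,\zeta\rangle=0$. This proves the claim.

We have $\overline{\cW g\xi}=\overline{\cW p\xi}$. Applying $\rho(p)$ to the claim gives
\[
\overline{\cW p\xi}=\overline{\cM p\xi}\oplus\overline{\cM g\xi}\simeq L_2(\cM)p\oplus L_2(\cM)p
\]
as left $\cM$-modules. So $y\mapsto\langle yp\xi,p\xi\rangle+\langle yg\xi,g\xi\rangle$ is a trace on the commutant of $\cM$ on this space. If $y$ commutes with $\cW$ the two summands are equal. Thus the cyclic vector $p\xi$ is tracial for the commutant of $\cW$. It is therefore also tracial for the corner of $\cW$ by the support $ps$ of its vector functional.

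\vspace{0.3cm}

\noindent {\bf Step 3. Conclusion.} Let $\cP\supseteq\cQ$ be amenable. Take $\phi\in S_\cP$, with parameter $h$ as in Step 1. Let $z_\pm$ be the spectral projections of $h$ at $\pm1$, and put $z_0=p-z_+-z_-$ and $z_1=1-p$.

We have $\phi(z_\pm\,\cdot\,)=\phi_\pm(z_\pm\,\cdot\,)$ and $\phi(z_1\,\cdot\,)=\psi(z_1\,\cdot\,)$. So $z_\pm\cP z_\pm\subseteq\cQ_\pm$ and $z_1\cP z_1\subseteq\widehat{\cQ}$. The support of $\phi(z_0\,\cdot\,)$ lies in $\cE$, and it equals $z_0s$ because $1+hg$ has no kernel under $z_0s$. Hence every $x\in z_0\cP z_0$ commutes with $z_0s$, so that $xs=sx\in ps\cW ps$. As $p$ centralizes $\psi$, Step 2 gives, for $T\in\cW$,
\[
\psi(xT)=\psi(xs\cdot psTps)=\psi(psTps\cdot xs)=\psi(Tx).
\]
So $z_0\cP z_0\subseteq\widehat{\cQ}$.
\end{proof}

\begin{rmk}\label{Rmk=Open}
The full Peterson--Thom conjecture for $\cM$ would follow if $\psi_\cQ$ were $\cP$-central for all diffuse amenable $\cQ\subseteq\cP$. In the situation of Theorem \ref{Thm=Three} the point is whether $\cQ_+=\cQ_-$, that is, whether a subalgebra fixing one of two ends must fix the other. Lemma \ref{Lem=Count} settles this under the hypotheses of Section \ref{Sect=Absorption}. We have not been able to do so for subalgebras that grow more slowly than linearly with respect to the length.
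\end{rmk}

\begin{thebibliography}{99}

\bibitem{Adams} S. Adams, \emph{Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology 33 (1994).

\bibitem{ACFI} J. F. Ariza Mej\'ia, I. Chifan, A. Fern\'andez Quero, A. Ioana, \emph{Amenable absorption in von Neumann algebras of hyperbolic groups}, arXiv:2606.10105.

\bibitem{Banica} T. Banica, \emph{Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$}, C. R. Acad. Sci. Paris 322 (1996).

\bibitem{BelinschiCapitaine} S. Belinschi, M. Capitaine, \emph{Strong convergence of tensor products of independent G.U.E. matrices}, arXiv:2205.07695.

\bibitem{BordenaveCollins} C. Bordenave, B. Collins, \emph{Norm of matrix-valued polynomials in random unitaries and permutations}, arXiv:2304.05714.

\bibitem{BoutonnetCarderi} R. Boutonnet, A. Carderi, \emph{Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups}, Geom. Funct. Anal. 25 (2015).

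\bibitem{Bowen} L. Bowen, \emph{Equivalence relations that act on bundles of hyperbolic spaces}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{BrownOzawa} N. Brown, N. Ozawa, \emph{C$^\ast$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Caspers} M. Caspers, \emph{Gradient forms and strong solidity of free quantum groups}, Math. Ann. 379 (2021).

\bibitem{ChifanSinclair} I. Chifan, T. Sinclair, \emph{On the structural theory of ${\rm II}_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{FimaVergnioux} P. Fima, R. Vergnioux, \emph{A cocycle in the adjoint representation of the orthogonal free quantum groups}, Int. Math. Res. Not. (2015).

\bibitem{Hayes} B. Hayes, \emph{A random matrix approach to the Peterson--Thom conjecture}, Indiana Univ. Math. J. 71 (2022).

\bibitem{HKS} W. Hebisch, M. G. Kuhn, T. Steger, \emph{Free group representations: duplicity on the boundary}, Trans. Amer. Math. Soc. 375 (2022).

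\bibitem{Houdayer} C. Houdayer, \emph{Gamma stability in free product von Neumann algebras}, Comm. Math. Phys. 336 (2015).

\bibitem{Isono} Y. Isono, \emph{Examples of factors which have no Cartan subalgebras}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{KuhnSteger} M. G. Kuhn, T. Steger, \emph{Monotony of certain free group representations}, J. Funct. Anal. 179 (2001).

\bibitem{MeiRicard} T. Mei, \'E. Ricard, \emph{Free Hilbert transforms}, Duke Math. J. 166 (2017).

\bibitem{OzawaComment} N. Ozawa, \emph{A comment on free group factors}, Banach Center Publ. 89 (2010).

\bibitem{OzawaPopa} N. Ozawa, S. Popa, \emph{On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

\bibitem{OzawaRieffel} N. Ozawa, M. Rieffel, \emph{Hyperbolic group C$^\ast$-algebras and free-product C$^\ast$-algebras as compact quantum metric spaces}, Canad. J. Math. 57 (2005).

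\bibitem{PetersonThom} J. Peterson, A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011).

\bibitem{Popa} S. Popa, \emph{Strong rigidity of ${\rm II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem{VaesVergnioux} S. Vaes, R. Vergnioux, \emph{The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. 140 (2007).

\bibitem{Vergnioux} R. Vergnioux, \emph{The property of rapid decay for discrete quantum groups}, J. Operator Theory 57 (2007).

\bibitem{Wen} C. Wen, \emph{Maximal amenability and disjointness for the radial masa}, J. Funct. Anal. 270 (2016).

\end{thebibliography}

\end{document}
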